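# Unbounded presilting complexes and infinite chains of admissible subcategories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field we construct an algebra with 16 simple modules and finite global dimension that has infinitely many indecomposable modules of projective dimension 3 with no extensions of positive degree among them. Thus the number of summands of a presilting complex is unbounded, even over a fixed algebra. Combining the construction with a phantom category, we obtain a smooth projective variety whose derived category contains infinitely many mutually orthogonal admissible subcategories. This disproves Kuznetsov's Noetherian conjecture.

## 1. Introduction

### The boundedness problem

Let $A$ be a finite-dimensional algebra, and let $|T|$ denote the number of non-isomorphic indecomposable summands of $T$. A module $T$ is *self-orthogonal* if $\operatorname{Ext}^{>0}_A(T,T)=0$, and *pretilting* if it also has finite projective dimension. A complex $T\in K^b(\operatorname{proj}A)$ is *presilting* if $\operatorname{Hom}(T,T[i])=0$ for all $i>0$.

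The boundedness problem, going back to Happel [Ha] (see also [En, §5]), asks whether such objects satisfy $|T|\le |A|$. The best previous results are as follows.

* The inequality holds for pretilting modules of projective dimension at most 1 [Bo], for pretilting modules over representation-finite algebras [RS], and for two-term presilting complexes [AIR]. Equality holds for silting complexes [AI], and hence for $\tau_n$-tilting modules [MM, Theorem 5.7].
* Using Krah's phantom [Kr], Kalck [Ka] found a presilting complex with $|T|=|A|$ that is not silting. Chang and Tang [CT] deduced a pretilting module with $|T|=|A|$ that is not tilting.
* The counterexample to the Auslander–Reiten conjecture [OA] gives a self-orthogonal module with $|T|>|A|$. This module necessarily has infinite projective dimension.

To my knowledge, no pretilting module or presilting complex with $|T|>|A|$ was known. We show that there is no bound at all.

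**Theorem A.** *Over every field $k$ there is a finite-dimensional algebra $A$, with an acyclic quiver on 16 vertices and global dimension at most 7, that has pairwise non-isomorphic indecomposable modules $M_1,M_2,\dots$ satisfying*
$$\operatorname{pd}M_m=3,\qquad \operatorname{Ext}^i_A(M_m,M_n)=0\quad\text{for all }m,n\text{ and all }i>0.$$
*If $k$ is algebraically closed, the family can be chosen so that every $\operatorname{Hom}_A(M_m,M_n)$ is one-dimensional and, for every $r$, some $2^r$ members have the same dimension vector.*

The case of projective dimension 2 is not decided here.

### The Noetherian conjecture

A full triangulated subcategory is *admissible* if its inclusion has both adjoints. Kuznetsov conjectured that, for a smooth projective variety $X$, every monotone chain of admissible subcategories of $D^b(X)$ stabilizes ([Ku1, §9], [Ku2, Conjecture 2.15], [CS, Conjecture 6.8]).

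He showed that this holds if all nonzero admissible subcategories have nonzero Hochschild homology. Phantom categories [GO, Kr] violate that hypothesis, and infinitely many inequivalent phantoms are now known [LS]. These results do not give an infinite chain in a single category.

**Theorem B.** *There is a smooth projective rational variety $X$ over $\mathbb C$, with a full exceptional collection, such that $D^b(X)$ contains nonzero admissible subcategories $\mathcal P_1,\mathcal P_2,\dots$ with $\operatorname{Hom}(\mathcal P_m,\mathcal P_n)=0$ whenever $m\neq n$.*

The sums $\mathcal P_1\oplus\dots\oplus\mathcal P_n$ form a strictly increasing chain of admissible subcategories, and their orthogonals form a strictly decreasing one.

### Method

We first design the Hom complex, and then realize it by a linear resolution truncated after three steps (§2). This resembles the idea of Martínez and Mendoza [MM, §3]: truncate a projective resolution, and translate Ext-vanishing for the module into the presilting condition for the truncated complex. A related passage from complexes to modules appears in [CT].

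The input is an infinite family of representations whose only unwanted cohomology lies in degree 2 (§4). In §3 we move that cohomology to degree 0. In §6, after tensoring with a phantom, we remove it entirely.

These two steps were suggested by Wall's trading of cells and by Efimov's dg version of the finiteness obstruction [Ef]. The algebra in §3 is a Koszul dual variant of Keller's deformed Calabi–Yau completion [Ke].

Throughout, $V^\vee$ is the linear dual of $V$, and paths are composed like functions.

## 2. From twisted objects to modules

Let $R=R^0\oplus\dots\oplus R^3$ be a finite-dimensional dg algebra with differential $\partial$. Fix nonzero orthogonal idempotents $e_i\in R^0$, $i\in I$, with sum $1$ and $\partial e_i=0$. Put $E=\bigoplus_i ke_i$. For finite-dimensional $I$-graded spaces $U,U'$ and a graded $E$-bimodule $W$, set
$$W(U,U')=\bigoplus_{i,j}e_jWe_i\otimes\operatorname{Hom}_k(U_i,U'_j).$$

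A *twisted object* is a pair $X=(U,\delta)$ with $U\ne0$, $\delta\in R^1(U,U)$ and $\partial\delta+\delta^2=0$. Given another one, $X'=(U',\delta')$, let $R(X,X')$ be the graded space $R(U,U')$ with differential
$$df=\partial f+\delta'f-(-1)^{|f|}f\delta .$$

**Lemma 2.1.** *There is a finite-dimensional triangular $4\times4$ matrix algebra $A(R)$ with diagonal entries $R^0$, and for each twisted object $X$ a module $M(X)$ of projective dimension 3, such that*
$$\operatorname{Ext}^i_{A(R)}(M(X),M(X'))\cong H^iR(X,X')\qquad(i\ge0).$$
*For $i=0$ this respects composition. The dimension vector of $M(X)$ depends only on $U$.*

*Proof.* Let $G=R\oplus\vartheta R$ be the graded algebra obtained by adjoining an element $\vartheta$ of degree 1 with
$$\vartheta^2=0,\qquad \vartheta r-(-1)^{|r|}r\vartheta=\partial r.$$
Put $\nabla=\vartheta+\delta\in G^1(U,U)$. Then
$$\nabla^2=0,\qquad \nabla'f-(-1)^{|f|}f\nabla=df\quad\text{for }f\in R(U,U').\tag{1}$$
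For any $V$, each element of $G^i(V,U)$ is uniquely of the form $f+\nabla g$ with $f\in R^i(V,U)$ and $g\in R^{i-1}(V,U)$. Hence we have an exact sequence
$$0\to G^0(V,U)\xrightarrow{\nabla}\cdots\xrightarrow{\nabla}G^i(V,U)\to R^i(V,U)\to0.\tag{2}$$

Let $A=A(R)$ have entry $G^{q-p}$ in row $q$ and column $p$, for $0\le p,q\le3$. Let $e_{i,q}$ be the idempotent $e_i$ in diagonal position $q$. The projective right modules $T^q(U)=\bigoplus_i e_{i,q}A\otimes U_i$ satisfy
$$\operatorname{Hom}_A(T^p(U),T^q(U'))=G^{q-p}(U,U').$$
Apply (2) with $V=E$, column by column. It shows that
$$0\to T^0(U)\xrightarrow{\nabla}T^1(U)\xrightarrow{\nabla}T^2(U)\xrightarrow{\nabla}T^3(U)$$
is a projective resolution of its cokernel $M(X)$. The resolution is minimal, because its maps are given by strictly triangular elements of $A$. Its terms depend only on $U$.

By (2) again,
$$\operatorname{Hom}_A(T^{3-i}(U),M(X'))=G^i(U,U')/\nabla'G^{i-1}(U,U')=R^i(U,U').$$
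By (1), the differential $f\mapsto f\nabla$ becomes $(-1)^{i+1}d$. This proves the formula for Ext. A cycle of degree 0 acts by left multiplication, so composition is respected. ∎

## 3. Moving cohomology from degree 2 to degree 0

Consider a finite quiver with vertex set $I$ and a finite list of relations of the form
$$r=r_0e_i+\sum_\alpha r_\alpha\alpha+\sum_{\alpha,\beta}r_{\alpha\beta}\alpha\beta .$$
Each relation is a combination of paths from some vertex $i$ to some vertex $j$, and we write $r:i\to j$. Finite-dimensional representations $Y,Y'$ satisfying the relations have a *presentation complex*
$$C(Y,Y'):\quad\bigoplus_i\operatorname{Hom}(Y_i,Y'_i)\xrightarrow{d_0}\bigoplus_{\alpha:i\to j}\operatorname{Hom}(Y_i,Y'_j)\xrightarrow{d_1}\bigoplus_{r:i\to j}\operatorname{Hom}(Y_i,Y'_j),$$
where
$$(d_0f)_\alpha=Y'_\alpha f_i-f_jY_\alpha,\qquad (d_1g)_r=\sum r_\alpha g_\alpha+\sum r_{\alpha\beta}(Y'_\alpha g_\beta+g_\alpha Y_\beta).\tag{3}$$
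Its $H^0$ is $\operatorname{Hom}(Y,Y')$. Writing extensions as block triangular matrices shows that its $H^1$ is $\operatorname{Ext}^1(Y,Y')$. Let $\chi(Y,Y')$ be its Euler characteristic.

Call a family $(Y_\lambda)$ *good* if, for all $\lambda,\mu$,
$$\dim\operatorname{Hom}(Y_\lambda,Y_\mu)=\delta_{\lambda\mu},\qquad \operatorname{Ext}^1(Y_\lambda,Y_\mu)=0,\qquad\chi(Y_\lambda,Y_\mu)=1.$$
The cohomology of $C(Y_\lambda,Y_\mu)$ is then one-dimensional. It lies in degree 0 if $\lambda=\mu$, and in degree 2 otherwise.

**Proposition 3.1.** *Assume that all constant terms $r_0$ vanish. Let $(Y_\lambda)$ be a good family indexed by a subset of $k$. Suppose there are a vertex $o$ and a loop $c$ at $o$ such that $(Y_\lambda)_o=k$ and $c$ acts on it by $\lambda$.*

*Then there are a dg algebra $R$ as in §2, depending only on the presentation and on $c$, and twisted objects $X_\lambda$ with underlying spaces $Y_\lambda$, such that:*

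1. *$H^*R(X_\lambda,X_\mu)$ is one-dimensional and lies in degree 0.*
2. *For $\lambda\ne\mu$, every composite of closed degree 0 maps $X_\lambda\to X_\mu\to X_\lambda$ is zero.*
3. *$R^0=E\oplus N^0$, where $N^0$ is a square-zero ideal with one basis element in $e_iN^0e_j$ for each relation $i\to j$.*

*Proof.* **The algebra $C$.** Let $C=E\oplus C^1\oplus C^2$ have basis elements $\xi_\alpha\in e_jC^1e_i$ for the arrows $\alpha:i\to j$ and $\omega_r\in e_jC^2e_i$ for the relations $r:i\to j$. Define
$$\partial E=0,\qquad\partial\xi_\alpha=\sum_r r_\alpha\omega_r,\qquad \xi_\alpha\xi_\beta=\sum_r r_{\alpha\beta}\omega_r.$$
This is a dg algebra, since it vanishes in degrees above 2. For a representation $Y$, the element $\delta_Y=\sum\xi_\alpha\otimes Y_\alpha$ satisfies $\partial\delta_Y+\delta_Y^2=0$. The twisted Hom complexes are exactly the presentation complexes.

**The dual bimodule.** Let $N=C^\vee[-2]$ be the dual dg bimodule, so that $N^i=(C^{2-i})^\vee$. The functional $t(n)=n(1)$ kills boundaries and graded commutators, and the pairing $(n,u)\mapsto t(nu)$ between $N$ and $C$ is perfect.

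Combine $t$ with the matrix trace. This gives a perfect pairing between $N(Y,Y')$ and $C(Y',Y)$, compatible with the twisted differentials. Therefore
$$H^iN(Y,Y')\cong H^{2-i}C(Y',Y)^\vee.\tag{4}$$

Let $\tau\in N^2=E^\vee$ take the value 1 on $e_o$ and 0 on the other $e_i$. It is closed, commutes with $E$, and is annihilated on both sides by $C^{>0}$.

Let $\theta:C\to N$ send $\xi_c$ to $\tau$ and all other basis elements to zero. It is $E$-bilinear of degree 1. Since $N^{\ge3}=0$, it is a derivation and $\partial\theta=\theta\partial=0$.

**The algebra $R$.** Put
$$R=C\oplus\eta C\oplus N.$$
Here $|\eta|=1$, $u\eta=(-1)^{|u|}\eta u$ for $u\in C$, and $\eta C\oplus N$ is a square-zero ideal. Define
$$\partial_R(u+\eta u'+n)=\partial u-\eta\,\partial u'+\bigl(\partial n+\tau u'-\theta(u)\bigr).$$
The stated properties of $\tau$ and $\theta$ show that $\partial_R$ is a derivation of square zero. The algebra lies in degrees $0,\dots,3$ and satisfies assertion 3.

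Set $X_\lambda=(Y_\lambda,\delta_{Y_\lambda}+\lambda\eta)$. Writing $\delta=\delta_{Y_\lambda}$, we have $\theta(\delta)=\lambda\tau$, so
$$\partial_R(\delta+\lambda\eta)+(\delta+\lambda\eta)^2=(\partial\delta+\delta^2)-\lambda\tau+\lambda\tau=0.$$
Thus $X_\lambda$ is a twisted object.

**Cohomology.** There is an exact sequence of complexes
$$0\to N(Y_\lambda,Y_\mu)\to R(X_\lambda,X_\mu)\to Q\to0,$$
where $Q=C(Y_\lambda,Y_\mu)\oplus\eta C(Y_\lambda,Y_\mu)$ has differential
$$f+\eta g\longmapsto df+\eta\bigl((\mu-\lambda)f-dg\bigr).$$

If $\lambda\neq\mu$, then $Q$ is a shifted cone of an isomorphism, so it is acyclic. By (4), the cohomology of $N(Y_\lambda,Y_\mu)$ is one-dimensional and lies in degree 0. This proves assertion 1 in this case. Assertion 2 follows because products of two elements of $N$ vanish.

If $\lambda=\mu$, then $H^*Q$ has basis $1,\eta$. By (4), the cohomology of $N(Y_\lambda,Y_\lambda)$ is one-dimensional and lies in degree 2. The connecting map sends $\eta$ to the class of $\tau$, which is nonzero because its trace is $\dim(Y_\lambda)_o=1$. Only the identity survives. ∎

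## 4. An infinite good family

In this section $k$ is algebraically closed. Put
$$\varphi(z)=z^2-2\ \text{ if }\operatorname{char}k\ne2,\qquad \varphi(z)=z^2+z+1\ \text{ if }\operatorname{char}k=2,$$
and let $\varphi^n$ be the $n$-th iterate. The orbit of 0 is $0,-2,2,2,\dots$ or $0,1,1,\dots$, so it never returns to 0.

Let $\Omega$ be the set of $\lambda\in k$ such that $\varphi^n(\lambda)=0$ for some $n\geq1$. This $n$ is unique, and we call it the *level* of $\lambda$. Since $0\notin\Omega$, the derivative $\varphi'$ has no zero in $\Omega$. By the chain rule, $\varphi^n$ is separable. In particular, there are $2^n$ elements of level $n$.

Take the quiver with vertices $o,s$, loops $a,b,x$ at $s$, a loop $c$ at $o$, and arrows $v:o\to s$ and $w:s\to o$. Let $\Pi$ be its path algebra modulo the five relations
$$ba+vw=x,\qquad ab=\varphi(x),\qquad av=0,\qquad wb=0,\qquad wv=c.\tag{5}$$

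For $\lambda$ of level $n$, put $\lambda_j=\varphi^{n-j}(\lambda)$, so that $\lambda_0=0$ and $\lambda_n=\lambda$. Define $Y_\lambda$ to have basis $y$ at $o$ and basis $u_1,\dots,u_n$ at $s$, with
$$xu_j=\lambda_ju_j,\qquad au_j=u_{j+1},\qquad bu_j=\lambda_{j-1}u_{j-1},$$
$$vy=u_n,\qquad wu_j=\delta_{jn}\lambda y,\qquad cy=\lambda y.$$
Here $u_0=u_{n+1}=0$. The relations (5) hold by direct substitution.

**Proposition 4.1.** *The family $(Y_\lambda)_{\lambda\in\Omega}$ is good.*

*Proof.* For representations of levels $m$ and $n$,
$$\chi=(1+mn)-(3mn+m+n+1)+(2mn+m+n+1)=1.$$

The eigenvalues of $x$ on $Y_\lambda$ are distinct. Hence a nonzero subrepresentation contains a basis vector, and applying $a,b,v,w$ shows that it contains all of them. So $Y_\lambda$ is simple. The action of $c$ distinguishes the $Y_\lambda$, which gives the condition on Hom.

It remains to split an arbitrary extension $0\to Y_\mu\to Z\to Y_\lambda\to0$. The relations imply
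$$xb=b\varphi(x),\qquad xv=vc.\tag{6}$$
Let $Z_j\subseteq Z_s$ be the generalized kernel of $\varphi^j(x)$. Then $Z_0=0$ and $Z_s=\bigoplus_{j\ge1}Z_j$. By (6), $bZ_j\subseteq Z_{j-1}$.

We claim that $\varphi^j(x)Z_j=0$. For $j=1$ this follows from $\varphi(x)=ab$ and $bZ_1=0$. For $j\geq2$, the operator $ab=\varphi(x)$ is invertible on $Z_j$, so $b$ is injective on $Z_j$. The claim now follows by induction from
$$b\,\varphi^j(x)=\varphi^{j-1}(x)\,b.$$

Since every $\varphi^j$ is separable, $x$ is diagonalizable on $Z_s$. The operator $c=wv$ is invertible on $Z_o$, so $v$ is injective. By (6), $c$ is diagonalizable as well.

We can therefore lift $y\in Y_\lambda$ to $\tilde y\in Z_o$ with $c\tilde y=\lambda\tilde y$. With $n$ the level of $\lambda$, define
$$\tilde u_n=v\tilde y,\qquad \tilde u_j=\lambda_j^{-1}b\tilde u_{j+1}\quad(1\le j<n).$$
By (6), $x\tilde u_j=\lambda_j\tilde u_j$, and hence $b\tilde u_1\in Z_0=0$. The relation $ab=\varphi(x)$ gives $a\tilde u_j=\tilde u_{j+1}$ for $j<n$. The last three relations in (5) give $a\tilde u_n=0$ and $w\tilde u_j=\delta_{jn}\lambda\tilde y$. These vectors define a splitting. ∎

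## 5. Proof of Theorem A

First let $k$ be algebraically closed. We change the presentation (5) to remove its constant terms and to ensure that the final quiver is acyclic.

Add vertices $o',s'$, arrows $h_i:i\to i'$, and an arrow $\alpha':i\to j'$ for each old arrow $\alpha:i\to j$. Replace the old relations by
$$h_j\alpha-\alpha'\quad(\alpha:i\to j),\qquad r_0h_j+\sum r_\alpha\alpha'+\sum r_{\alpha\beta}\alpha'\beta\quad(r:i\to j).$$
The representations in which both $h_i$ are invertible form an extension-closed full subcategory, equivalent to the category of representations of $\Pi$. Extend $Y_\lambda$ by taking $h_i=\mathrm{id}$.

If the terms of the old presentation complex have dimensions $c_0,c_1,c_2$, those of the new one have dimensions $2c_0,\ c_0+2c_1,\ c_1+c_2$. So $\chi$ is unchanged, and the family is still good.

Apply Proposition 3.1 and Lemma 2.1, and put $A=A(R)$ and $M_\lambda=M(X_\lambda)$. These modules have projective dimension 3 and satisfy
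$$\operatorname{Hom}_A(M_\lambda,M_\mu)\cong k,\qquad \operatorname{Ext}^{>0}_A(M_\lambda,M_\mu)=0.$$
They are therefore indecomposable. They are pairwise non-isomorphic by assertion 2 of Proposition 3.1. The $2^n$ modules of level $n$ have the same dimension vector.

The algebra $A$ has 16 idempotents $e_{i,q}$. Give $e_{i,q}$ height $2q$ if $i$ is primed, and height $2q+1$ otherwise. Every relation runs from an unprimed to a primed vertex. By assertion 3, $A$ is therefore spanned by these idempotents and by spaces $eAe'$ with $e$ strictly higher than $e'$. Its quiver is thus acyclic, with no path longer than 7. Hence $\operatorname{gl.dim}A\le7$.

Now let $k$ be arbitrary. The algebra $A$ is defined over the prime field. The module $M_\lambda$ is defined over the finite separable extension $k(\lambda)$ of $k$. Restricting scalars gives an $A$-module $\widetilde M_\lambda$ over $k$ with
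$$\widetilde M_\lambda\otimes_k\bar k\cong\bigoplus_{\mu\text{ conjugate to }\lambda}M_\mu.$$
Conjugation preserves levels, so there are infinitely many conjugacy classes. For each class choose one indecomposable summand of $\widetilde M_\lambda$. By the Krull–Schmidt theorem over $\bar k$, these summands are pairwise non-isomorphic. Their projective dimensions and the vanishing of Ext can be checked after extension to $\bar k$. ∎

**Corollary 5.1.** *For every $r$, the algebra $A$ has a four-term presilting complex with $r$ non-isomorphic indecomposable summands. It also has a module $M$ with $|M|=r$ that is $\tau_n$-rigid, in the sense of [MM], for all $n\ge3$.*

*Proof.* Take $M=M_1\oplus\dots\oplus M_r$ and its minimal projective resolution. By [MM, Theorem 3.4], a module is $\tau_n$-rigid exactly when that resolution, truncated in degrees $\geq-n$, is presilting. ∎

## 6. Proof of Theorem B

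We work over $\mathbb C$, with left modules, and write $P^e=P\otimes P^{\mathrm{op}}$. We use the following published results.

* **Krah [Kr].** Let $S$ be the blow-up of $\mathbb P^2$ in ten general points. Then $D^b(S)$, which has a full exceptional collection of length 13, contains a nonzero admissible subcategory $\mathcal P$ with $K_0(\mathcal P)=0$.
* **Balmer–Schlichting [BS] and Thomason [Th, Theorem 2.1].** The idempotent completion $\mathcal Q^\natural$ of an essentially small triangulated category $\mathcal Q$ is triangulated. An object of $\mathcal Q^\natural$ is isomorphic to an object of $\mathcal Q$ if its class lies in the image of $K_0(\mathcal Q)$.
* **Orlov [Or, Theorem 5.8].** A proper pretriangulated dg category with a full exceptional collection embeds fully faithfully in $D^b(X)$ for some smooth projective rational variety $X$ with a full exceptional collection.
* **Bondal–Kapranov [BK].** An admissible subcategory of the derived category of a smooth projective variety is saturated. Consequently, its image under any fully faithful exact functor into an Ext-finite triangulated category is admissible.

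### 6.1 The phantom

Choose a classical generator of $\mathcal P$ and write $\mathcal P=\operatorname{perf}P$. The dg algebra $P$ is smooth and proper, because $\mathcal P$ is admissible in $D^b(S)$ [Or]. Adding a full exceptional collection to the generator gives a proper dg algebra $P'$ and an idempotent $\varepsilon$ with
$$\operatorname{perf}P'=D^b(S),\qquad P=\varepsilon P'\varepsilon.$$

The category $\operatorname{perf}(P'\otimes P^{\mathrm{op}})$ has a semiorthogonal decomposition into 13 copies of $\mathcal P^{\mathrm{op}}$, so its Grothendieck group vanishes. It also has $\operatorname{perf}P^e$ as a semiorthogonal component. Hence
$$K_0(\operatorname{perf}P^e)=0.\tag{7}$$

### 6.2 A finite-dimensional model of $\Pi$

Put $\lambda_0=0$ and $\lambda_n=\sqrt{2+\lambda_{n-1}}>0$, and write $Y_n=Y_{\lambda_n}$ for $n\ge1$.

The algebra $\Pi$ has a conjugate-linear anti-involution $*$ that fixes the vertices, $x$ and $c$, and exchanges $a\leftrightarrow b$ and $v\leftrightarrow w$. Give $Y_n$ a Hermitian inner product for which its basis is orthogonal and
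$$\|u_{j+1}\|^2=\lambda_j\|u_j\|^2\quad(j<n),\qquad \|u_n\|^2=\lambda_n\|y\|^2.$$
Then $p^*$ acts as the adjoint of $p$ for every $p\in\Pi$.

Let $B$ be the algebra with six vertices $(i,l)$, where $i\in\{o,s\}$ and $l\in\{0,1,2\}$, defined as follows. For $l=0,1$ it has arrows $h_l:(i,l)\to(i,l+1)$, and an arrow $\alpha_l:(i,l)\to(j,l+1)$ for each arrow $\alpha:i\to j$ of $\Pi$. Its relations are
$$h_1\alpha_0=\alpha_1h_0,\qquad r_0h_1h_0+\sum r_\alpha h_1\alpha_0+\sum r_{\alpha\beta}\alpha_1\beta_0=0,$$
with $r$ running through (5).

In any representation of $B$ in a linear category with all $h_l$ invertible, the maps $h_0^{-1}\alpha_0$ satisfy the relations of $\Pi$. In particular, $\Pi$-modules form an extension-closed full subcategory of $B$-modules, and we regard $Y_n$ as a $B$-module.

The terms of the presentation complex over $B$ have dimensions $3c_0,\ 2c_0+2c_1,\ c_1+c_2$. So the family $(Y_n)$ is still good. The group $\operatorname{Ext}^2_B$ embeds in $H^2$ of the presentation complex, since a presentation gives the first three terms of a projective bimodule resolution. Also $\operatorname{gl.dim}B\le2$, since there are no paths of length 3. Therefore
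$$\operatorname{RHom}_B(Y_n,Y_n)=\mathbb C.\tag{8}$$

### 6.3 A bimodule supported on the diagonal

Put $\Lambda=B\otimes P$. For a complex $L$ of $B$-bimodules or a dg $\Lambda$-bimodule $L$, define
$$\operatorname{ev}_{mn}(L)=Y_m^\vee\otimes^{\mathbf L}_BL\otimes^{\mathbf L}_BY_n.$$
This lies in $D(\mathbb C)$ or $D(P^e)$, respectively.

**Lemma 6.1.** *There are $L\in\operatorname{perf}\Lambda^e$ and morphisms $\sigma_o,\sigma_s:L\to\Lambda$ such that:*

1. *$\operatorname{ev}_{mn}(L)=0$ for $m\neq n$.*
2. *$\operatorname{ev}_{nn}(\sigma_o)$ is an isomorphism, and $\operatorname{ev}_{nn}(\sigma_s)=n\operatorname{ev}_{nn}(\sigma_o)$.*

*Proof.* Let $\mathcal Q_0$ and $\mathcal Q$ be the Verdier quotients of $\operatorname{perf}B^e$ and $\operatorname{perf}\Lambda^e$ by the objects killed by every $\operatorname{ev}_{mn}$. A morphism in either quotient is invertible if all its evaluations are invertible.

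**Step 1: lifting the presentation complex.** For $i,j\in\{o,s\}$, put $F_{ij}=Be_{(i,0)}\otimes e_{(j,0)}B$. Then
$$\operatorname{ev}_{mn}(F_{ij})=\operatorname{Hom}((Y_m)_i,(Y_n)_j).$$
The maps of projective bimodules induced by the arrows $h_l$, in either tensor factor, are invertible in $\mathcal Q_0$. By §6.2, we obtain commuting left and right actions of $\Pi$ on the collection $(F_{ij})$ in $\mathcal Q_0$. Thus every operator $f\mapsto\sum qfp$, with $p,q\in\Pi$, lifts to $\mathcal Q_0$, and identities in $\Pi\otimes\Pi^{\mathrm{op}}$ remain valid there.

In particular, the formulas (3) for the presentation (5) give morphisms
$$F^0\xrightarrow{d_0}F^1\xrightarrow{d_1}F^2,\qquad d_1d_0=0,$$
in $\mathcal Q_0$, with $F^0=F_{oo}\oplus F_{ss}$. They evaluate to the presentation complexes $C(Y_m,Y_n)$ over $\Pi$.

**Step 2: the harmonic projection.** Replace each operator $f\mapsto qfp$ by $f\mapsto q^*fp^*$. This gives morphisms $d_0^*,d_1^*$ in the reverse direction, with $d_0^*d_1^*=0$. They evaluate to the Hilbert–Schmidt adjoints of $d_0,d_1$.

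As in finite-dimensional Hodge theory, consider
$$\square=d_0d_0^*+d_1^*d_1\in\operatorname{End}(F^1).$$
On each evaluation its kernel is $\ker d_1\cap(\operatorname{im}d_0)^\perp$. This is zero because $\operatorname{Ext}^1_\Pi(Y_m,Y_n)=0$. Hence $\square$ is invertible in $\mathcal Q_0$.

Set
$$e=1-d_0^*\square^{-1}d_0\in\operatorname{End}(F^0).$$
The operator $\square$ commutes with $d_0d_0^*$, and $d_0d_0^*d_0=\square d_0$. It follows that $d_0e=0$, and therefore $e^2=e$. The image of $\operatorname{ev}_{mn}(e)$ is $\ker d_0$. This is zero for $m\ne n$ and is $\mathbb C\cdot\mathrm{id}$ for $m=n$.

Let $\mu_i:F^0\to B$ be projection to $F_{ii}$ followed by multiplication. By (8), $\operatorname{ev}_{nn}(B)=\mathbb C$, and $\operatorname{ev}_{nn}(\mu_i)$ is the trace at the vertex $i$. On the identity, $\mu_o$ takes the value 1 and $\mu_s$ takes the value $n$.

**Step 3: splitting the idempotent.** For $W\in\operatorname{perf}P^e$, the functor $-\otimes_{\mathbb C} W$ descends to $\mathcal Q_0\to\mathcal Q$. Let $\Phi(W)\in\mathcal Q^\natural$ be the image of the idempotent $e\otimes W$.

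Representing $e$ by a roof shows that $e\otimes W$ is natural in $W$ and compatible with shifts. A direct summand of a distinguished triangle is distinguished, so $\Phi$ is exact. Since $P$ is smooth, it belongs to $\operatorname{perf}P^e$, and (7) gives $[\Phi(P)]=0$. By Thomason's theorem we may take $\Phi(P)$ in $\mathcal Q$.

Represent the morphism
$$\Phi(P)\to F^0\otimes P\xrightarrow{(\mu_o,\mu_s)\otimes P}\Lambda\oplus\Lambda$$
by a roof $\Phi(P)\xleftarrow{\sim}L\xrightarrow{(\sigma_o,\sigma_s)}\Lambda\oplus\Lambda$. The evaluations extend to $\mathcal Q^\natural$, because $D(P^e)$ is idempotent complete. Both assertions now follow from Step 2. ∎

### 6.4 Gluing

Choose a semi-free bimodule $J$ fitting into a triangle
$$L\xrightarrow{(\sigma_o,\sigma_s)}\Lambda\oplus\Lambda\xrightarrow{\ \iota\ }J\to L[1],\tag{9}$$
and put
$$\Gamma=\begin{pmatrix}\Lambda&0\\J&\Lambda\end{pmatrix}.$$
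A $\Gamma$-module is a triple $(Z,Z',\psi)$ consisting of two $\Lambda$-modules and a map $\psi:J\otimes_\Lambda Z\to Z'$.

**Proposition 6.2.** *There are fully faithful exact functors $\operatorname{perf}P\to\operatorname{perf}\Gamma$, indexed by $n\geq1$, whose images are mutually orthogonal.*

*Proof.* Let $Z_n$ be the tensor product of a finite projective resolution of $Y_n$ with $P$. It is a $\Lambda$–$P$-bimodule. Adjunction gives isomorphisms, natural in the bimodule $L$,
$$\operatorname{RHom}_\Lambda(L\otimes^{\mathbf L}_\Lambda Z_n,Z_m)\cong\operatorname{RHom}_P(\operatorname{ev}_{mn}L,P),\tag{10}$$
$$\operatorname{Hom}_{D(\Lambda\otimes P^{\mathrm{op}})}(L\otimes^{\mathbf L}_\Lambda Z_n,Z_m)\cong\operatorname{Hom}_{D(P^e)}(\operatorname{ev}_{mn}L,P).\tag{11}$$

By (11) and Lemma 6.1, $(n\sigma_o-\sigma_s)\otimes Z_n=0$. Triangle (9) therefore gives a morphism
$$\psi_n:J\otimes_\Lambda Z_n\to Z_n\qquad\text{with}\qquad\psi_n\circ(\iota\otimes1)=(n,-1)$$
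in $D(\Lambda\otimes P^{\mathrm{op}})$. Its source is semi-free over $\Lambda\otimes P^{\mathrm{op}}$, so we can represent $\psi_n$ by an actual map of dg bimodules. Thus $W_n=(Z_n,Z_n,\psi_n)$ is a $\Gamma$–$P$-bimodule.

There is an exact sequence of $\Gamma$-modules
$$0\to(0,J\otimes_\Lambda Z_n,0)\to(Z_n,J\otimes_\Lambda Z_n,\mathrm{id})\oplus(0,Z_n,0)\to W_n\to0.$$
The module $Z_n$ is perfect over $\Lambda$. So is $J\otimes_\Lambda Z_n$, since $J$ is a perfect bimodule and $Z_n$ has finite-dimensional total cohomology. Hence $W_n$ is perfect over $\Gamma$. The same sequence gives a triangle
$$\operatorname{RHom}_\Gamma(W_n,W_m)\to\operatorname{RHom}_\Lambda(Z_n,Z_m)^{\oplus2}\xrightarrow{\kappa}\operatorname{RHom}_\Lambda(J\otimes_\Lambda Z_n,Z_m)\to,$$
where $\kappa(f,f')=f'\psi_n-\psi_m(1\otimes f)$. On cohomology,
$$\iota^*\kappa(f,f')=(nf'-mf,\ f-f').\tag{12}$$

Suppose $m\ne n$. By (9), (10) and Lemma 6.1, $\iota^*$ is an isomorphism. The map (12) is invertible as well. Therefore $\operatorname{RHom}_\Gamma(W_n,W_m)=0$.

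Suppose $m=n$. By (10) and Lemma 6.1, $\sigma_o^*$ is an isomorphism and $\sigma_s^*=n\sigma_o^*$. The long exact sequence of (9) shows that $\iota^*$ is injective, with image the pairs $(ng,-g)$. By (12), $\kappa$ is then surjective on cohomology, with kernel the pairs $(f,f)$. Hence
$$\operatorname{RHom}_\Gamma(W_n,W_n)\xrightarrow{\sim}\operatorname{RHom}_\Lambda(Z_n,Z_n).$$
By (8), the right action of $P$ identifies the target with $P^{\mathrm{op}}$. So the action map $P^{\mathrm{op}}\to\operatorname{RHom}_\Gamma(W_n,W_n)$ is a quasi-isomorphism.

Since $P$ classically generates $\operatorname{perf}P$, the functors $W_n\otimes^{\mathbf L}_P-$ are fully faithful and have mutually orthogonal images. ∎

### 6.5 Passing to a variety

Put
$$\Lambda'=B\otimes P',\qquad J'=\Lambda'\varepsilon\otimes_\Lambda J\otimes_\Lambda\varepsilon\Lambda',\qquad\Gamma'=\begin{pmatrix}\Lambda'&0\\J'&\Lambda'\end{pmatrix}.$$
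The bimodule $J'$ is perfect, so $\Gamma'$ is proper. The algebra $\Gamma$ is the corner of $\Gamma'$ cut out by $\operatorname{diag}(\varepsilon,\varepsilon)$. Induction therefore embeds $\operatorname{perf}\Gamma$ fully faithfully in $\operatorname{perf}\Gamma'$.

The category $\operatorname{perf}\Gamma'$ has a semiorthogonal decomposition into two copies of $\operatorname{perf}\Lambda'$. Each of these decomposes into six copies of $D^b(S)$, because $B$ has an acyclic quiver on six vertices. So $\operatorname{perf}\Gamma'$ has a full exceptional collection.

By Orlov's theorem, $\operatorname{perf}\Gamma'$ embeds in $D^b(X)$ for a smooth projective rational variety $X$ with a full exceptional collection. Proposition 6.2 gives infinitely many mutually orthogonal copies of $\mathcal P$ in $D^b(X)$. Each is admissible by the theorem of Bondal and Kapranov. This proves Theorem B. ∎
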